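\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Shock-free transonic flows past smooth bodies\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation of steady potential flow
$$\dv\left(\rho(|\nabla\varphi|^2)\nabla\varphi\right)=0$$
outside a bounded body in $\R^3$, with a uniform subsonic stream at infinity.

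Flows with a supersonic region and no shock are exceptional in the plane, where examples are designed by means of the hodograph transformation. In space they have been computed numerically but, to our knowledge, their existence had not been proved.

We prove that they exist for every Mach number close enough to one. The body is bounded by a smooth surface of revolution, it can be taken close to any given slender profile, and the flow is of class $C^\infty$ up to the boundary.

\medskip
\noindent{\bf Mathematics Subject Classification 2020:} 76H05, 35M12, 35Q31, 35A10.

\medskip
\noindent{\bf Key words:} transonic flow, shock-free design, equation of mixed type, slender body, prescribed interface, Cauchy-Kovalevskaya theorem.
\end{abstract}

\section{Introduction}

Let $\B\subset\R^3$ be a compact set with smooth boundary, and let us write the points of space as $X=(x,y)\in\R\times\R^2$. The steady irrotational flow of a polytropic gas past $\B$ is governed by
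\begin{align}
\dv\left(\rho(|\nabla\varphi|^2)\nabla\varphi\right)&=0 &&\text{in }\R^3\setminus\B,\label{eq}\\
\partial\varphi/\partial n&=0 &&\text{on }\partial\B,\label{slip}\\
\nabla\varphi&\to(1,0,0) &&\text{as }|X|\to+\infty,\label{infty}
\end{align}
where
$$\rho(q^2):=\left(1-\frac{\gamma-1}{2}M^2(q^2-1)\right)^{1/(\gamma-1)}.$$
Here $\gamma>1$ is the adiabatic exponent and $M\in(0,1)$ is the Mach number at infinity. A smooth solution with positive density solves the steady Euler system, with velocity $\nabla\varphi$ and pressure $\rho^\gamma/(\gamma M^2)$.

Equation (\ref{eq}) is elliptic in the \emph{subsonic} region $|\nabla\varphi|<q_*$, and hyperbolic in the \emph{supersonic} region $|\nabla\varphi|>q_*$, where
\begin{equation}\label{qstar}
q_*^2=1+\frac{2(1-M^2)}{(\gamma+1)M^2}.
\end{equation}
For a given body, a smooth subsonic flow exists as long as $M$ stays below a critical value (see \cite{Shi,Bers} in the plane and \cite{FG,DO} in space). Beyond that value one expects a supersonic pocket which ends with a shock. Whether the shock can be avoided was the subject of the so-called transonic controversy, for which we refer to \cite{Bers,Chen}.

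In the plane the answer has two parts. Morawetz \cite{Mor} proved that a shock-free transonic flow does not survive small changes of the profile inside the pocket. On the other hand, special shock-free profiles can be designed (see \cite{BGK}), because the hodograph transformation makes the plane equation linear.

In dimension three the hodograph equation is not linear, even for axisymmetric flows, and the evidence for the existence of shock-free flows is numerical. Shock-free wings have been computed by the fictitious gas method \cite{SYFS,See}. Shock-free slender bodies of revolution have been computed, in the small disturbance approximation, in \cite{Buck}. The existence theorems for smooth transonic flows that we know concern other geometries: plane de Laval nozzles \cite{WX}, ducts with an external force \cite{WeX}, and spiral flows between two cylinders \cite{WXY,Spiral}. They leave open the basic question: is there a bounded body in $\R^3$ which admits a shock-free transonic flow in a uniform subsonic stream?

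We answer this question affirmatively.

\begin{thm}\label{thm:main}
For every $\gamma>1$ there exists $M_0<1$ with the following property.

For every $M\in(M_0,1)$ there exist a compact body $\B\subset\R^3$, whose boundary is a $C^\infty$ surface diffeomorphic to a sphere, and a solution $\varphi$ of (\ref{eq}), (\ref{slip}), (\ref{infty}), of class $C^\infty$ up to $\partial\B$ and with positive density, whose supersonic region is nonempty and bounded.
\end{thm}

Our bodies are slender bodies of revolution. For a body of thickness $\delta$ the relevant quantity is the transonic similarity parameter (see \cite{CC})
$$K:=\frac{1-M^2}{\delta^2}.$$
Theorem~\ref{thm:main} is the case $K=K_0$ of the next statement, which shows that every slender profile can be approximated by shock-free ones, in a range of values of $K$ that grows without bound as $\delta\to0$.

\begin{thm}\label{thm:slender}
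Let $\gamma>1$ and $\eta>0$, and let $R:[-1,1]\to[0,+\infty)$ be a continuous function with $R(\pm1)=0$. Then there exist positive constants $K_0$, $\kappa$, $\delta_0$, and an open interval $I_0\subset(-1,1)$, with the following property.

If $0<\delta<\delta_0$ and $K_0\le K\le\kappa\log(1/\delta)$, then the conclusion of Theorem~\ref{thm:main} holds for a body
$$\B=\{x_-\le x\le x_+,\ |y|\le b(x)\},\qquad -1<x_-<x_+<1,$$
whose profile, extended by zero, satisfies $|b-\delta R|\le\eta\delta$ in $[-1,1]$.

Moreover, the flow is supersonic in the nonempty set
\begin{equation}\label{pocket}
\left\{x\in I_0,\quad b(x)\le|y|\le\frac{e^{-K/\kappa}}{\sqrt{1-M^2}}\right\}.
\end{equation}
\end{thm}

The pocket is therefore not small. If $K$ is fixed and $\delta\to0$, it reaches a distance of order $1/\delta$ from a body of length at most two.

The plan of the proof comes from a paper by Ghisi and Gobbino \cite{GG} on another equation that changes type, the forward-backward parabolic equation of Perona and Malik. They draw the boundary of the backward region beforehand, solve on each side in the direction allowed by the equation, and take as initial datum in the backward region whatever the construction returns. Their example depends on the lower order term that radial symmetry adds to the one-dimensional equation.

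In the same spirit we fix a thin spindle-shaped surface $\Sigma$ beforehand. Outside $\Sigma$ we solve an elliptic problem. Inside $\Sigma$ we solve a Cauchy problem towards the axis, and we read off the body from its solution. Here too a radial lower order term drives the construction, since it is $\varphi_r/r$ that accelerates the gas beyond the speed of sound (see Remark~\ref{rmk:log}). One step is different. In \cite{GG} the interface is the set where the equation degenerates, and the degeneracy makes the pieces match. Our interface lies in the subsonic region, and the pieces match because the flow is analytic along it.

We borrow three other ideas. Solving an artificial elliptic problem first, and then redesigning the body, is the principle of the fictitious gas method \cite{SYFS}. The logarithmic growth of the velocity near the axis is classical in slender body theory \cite{CC}. Analyticity is obtained by the parameter trick, as in \cite{Ang}.

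Let us point out the limits of the result. The body is an output of the construction, as Morawetz's theorem leads one to expect, and we claim nothing for a body prescribed exactly. Our bodies are not convex near their ends, and we do not treat Mach numbers far from one.

In section~\ref{sec:sub} we state three subproblems and deduce Theorem~\ref{thm:slender} from them. In section~\ref{sec:outer} we solve the subsonic problem and prove analyticity along $\Sigma$. In section~\ref{sec:inner} we solve the Cauchy problem. In section~\ref{sec:ends} we replace the pointed ends of the body with smooth ones.

\section{The three subproblems}\label{sec:sub}

Theorem~\ref{thm:slender} allows an error $\eta\delta$ in the profile. By the Weierstrass theorem we can therefore assume that
$$R=\ell^5P,\qquad \ell(x):=1-x^2,$$
where $P$ is a polynomial with $p_0:=\min_{[-1,1]}P>0$. We set $S:=R^2/2$ in $[-1,1]$ and $S:=0$ elsewhere, and also
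$$\beta:=\sqrt{1-M^2},\qquad \lambda:=\delta\beta,\qquad \ep:=1/K=\delta^2/\beta^2.$$

The construction has two small parameters. First we fix $\theta\in(0,1/8)$, small in terms of $\gamma$, $P$, $\eta$. Then we require $\ep\le\ep_0(\theta)\le 1$, so that
\begin{equation}\label{sizes}
\delta^2\le\lambda\le\delta\le\sqrt\ep.
\end{equation}
Until the end of section~\ref{sec:inner}, the constants $C$ and the symbol $O(\cdot)$ depend only on $\gamma$ and $P$, while $o(1)$ is a quantity bounded by $C(\theta)\sqrt\ep$. We reduce $\ep_0(\theta)$ finitely many times without further mention.

\subsection{The rescaled equation}

Let us set
$$\omega:=|y|,\qquad Y:=\beta y,\qquad r:=|Y|,\qquad \varphi=x+\delta^2\Phi(x,Y).$$
Derivatives of $\Phi$ always refer to the variables $(x,Y)$. If $\nabla\Phi=(u,\xi)$, then
$$|\nabla\varphi|^2=1+2z_1+z_1^2+z_2,\qquad z_1:=\delta^2u,\quad z_2:=\delta^2\lambda^2\,\xi\cdot\xi.$$
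The density is a holomorphic function of $(z_1,z_2)$ in a bidisc independent of $M$. In that bidisc Taylor's formula gives
$$(1+z_1)\rho=1+\beta^2z_1+z_1^2g_1+z_2g_2,$$
with $g_1$, $g_2$ holomorphic, bounded uniformly in $M$, and real for real arguments. Hence $\rho\nabla\varphi=(1+\lambda^2J^x,\delta^2\beta J^Y)$, where
\begin{equation}\label{J}
J^x:=u+\ep u^2g_1+\delta^2(\xi\cdot\xi)g_2,\qquad J^Y:=\rho\,\xi,
\end{equation}
and equation (\ref{eq}) becomes $\dv J=0$. We write $J=\nabla\Phi+F(\nabla\Phi)$. On any fixed ball of $\C^3$, and for $\ep$ small, $F$ is holomorphic, and $F$ and its derivatives are bounded by multiples of $\ep$.

For an axisymmetric $\Phi$ we set $u:=\Phi_x$ and $v:=\Phi_r$. Away from the axis, the equation is locally equivalent to the existence of a function $\Psi$ such that
\begin{equation}\label{stream}
\Psi_r=rJ^x,\qquad \Psi_x=-r\rho v.
\end{equation}
Then $\psi:=\omega^2/2+\delta^2\Psi$ is the usual stream function, namely $\psi_\omega=\omega\rho\varphi_x$ and $\psi_x=-\omega\rho\varphi_\omega$. In particular (\ref{slip}) holds on the level surfaces of $\psi$.

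\subsection{The three regions}

In the slab $|x|<1$ we use the coordinates $(s,t)$ defined by
$$x=\tanh s,\qquad r=t\,\ell(x)^6.$$
The interface is $\Sigma:=\{t=\theta\}$. The surface $\omega=\delta R(x)$ has equation $t=\lambda P/\ell$. Thus it lies inside $\Sigma$ in the middle, and outside $\Sigma$ near the tips $(\pm1,0)$. We define $t_*>0$ and $x_1,\bar x\in(0,1)$ by
$$t_*:=\frac{\lambda p_0}{2},\qquad \ell(x_1)=\frac{\lambda p_0}{5\theta},\qquad \bar x:=\frac{1+x_1}{2}.$$
The three regions are the \emph{outer region} $\{|x|\le x_1,\ t\ge\theta\}$, the \emph{ends} $\{|x|\ge x_1\}$, and the \emph{inner region} $\{|x|\le x_1,\ t_*\le t\le\theta\}$.

Instead of imposing a boundary condition on $\Sigma$, we change the equation inside it. Let $\chi_0:[0,+\infty)\to[0,1]$ be a smooth function, equal to $0$ in $[0,1/4]$ and to $1$ in $[1/2,+\infty)$. Let $f_0\in C_c^\infty((0,1/2))$ satisfy $\int f_0(\vartheta)\vartheta\,d\vartheta=1$. For $|x|<1$ we set
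$$\chi:=\chi_0(t/\theta),\qquad f:=\theta^{-2}\ell^{-12}S'(x)f_0(t/\theta),$$
while $\chi:=1$ and $f:=0$ for $|x|\ge1$. The \emph{modified equation} is
\begin{equation}\label{mod}
\dv\left(\nabla\Phi+\chi F(\nabla\Phi)\right)=f.
\end{equation}
It is the true equation outside $\{t\le\theta/2\}$. To an axisymmetric solution we associate
\begin{equation}\label{Psi}
\Psi(x,r):=\int_0^r\left(u+\chi F^x(\nabla\Phi)\right)r'\,dr'-S(x),
\end{equation}
and the corresponding $\psi$. Since $\int_0^\infty fr\,dr=S'(x)$, this function satisfies (\ref{stream}) for $t\ge\theta/2$.

\subsection{The three statements}

\begin{thm}[Subsonic problem]\label{thm:outer}
There exists $C_0$ such that, setting $N:=C_0\theta^{-3/2}$, the following holds for $\ep$ small. Equation (\ref{mod}) has an axisymmetric solution $\Phi^0$ in $\R^3$, smooth except at the two tips. Its gradient is continuous and vanishes at infinity, and
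$$\|\nabla\Phi^0\|_{L^\infty}+\|D^2\Phi^0\|_{L^4}\le N.$$

Moreover, for $x_1\le|x|<1$ the stream function $\psi^0(x,\cdot)$ is increasing and has exactly one zero $\omega=b_0(x)$. This zero lies in $\{t\ge4\theta\}$, and
$$b_0=\delta R\,(1+o(1)),\qquad xb_0'<0,\qquad b_0''>0.$$
\end{thm}

For $|x_0|<1$ let $B(x_0)$ be the ball, in the variables $(x,Y)$, with center $(x_0,0)$ and radius $\ell(x_0)/4$. It is contained in $\{|x|\le\bar x\}$ when $|x_0|\le x_1$. We call $\Phi$ \emph{admissible} if it is a smooth axisymmetric solution of (\ref{mod}) in the slab $\{|x|\le\bar x\}$, with $|\nabla\Phi|\le2N$ in the slab and $\|D^2\Phi\|_{L^4(B(x_0))}\le2N$ for every $|x_0|\le x_1$.

\begin{thm}[The ends]\label{thm:ends}
For $\ep$ small there exist an admissible $\Phi$, numbers $x_-\in(-1,-\bar x)$ and $x_+\in(\bar x,1)$, and a continuous function $b\ge0$ on $\{|x|\ge x_1\}$, positive exactly for $x_-<x<x_+$, with the following properties.
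\begin{enumerate}
\item We have $b\le2\delta R$ for $|x|\le1$. The graph $\omega=b(x)$, for $x\in[x_-,x_+]$, generates a smooth surface, poles included, and $b$ is smooth where it is positive.
\item For $x_1\le|x|\le\bar x$ this surface lies in $\{t>\theta\}\cap\{\psi=0\}$.
\item The potential $\varphi=x+\delta^2\Phi$ extends smoothly to $\{|x|\ge x_1,\ \omega\ge b(x)\}$. In this set and in the outer region it is a subsonic solution of (\ref{eq}) which satisfies (\ref{infty}), and it satisfies (\ref{slip}) on the surface.
\end{enumerate}
\end{thm}

\begin{thm}[Cauchy problem]\label{thm:inner}
Let $\theta$, and then $\ep$, be small enough, and let $\Phi$ be admissible. Then the restrictions of $\Phi$ and $\Psi$ to the outer region can be continued to the inner region as a smooth solution of (\ref{stream}). In the inner region we have $\rho=1+o(1)$, $\varphi_x=1+o(1)$, and
\begin{gather}
|\Psi+S|\le C\sqrt\theta\,S,\label{est:Psi}\\
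u=\left(-S''(x)+O(\sqrt\theta)\right)\log(\theta/t)+O(N).\label{est:u}
\end{gather}
\end{thm}

\begin{rmk}\label{rmk:log}
Near the axis the dominant part of the equation is $\Phi_{rr}+\Phi_r/r=0$, so that $\Phi\approx S'(x)\log r$. Where $S''<0$, the axial velocity grows like $\log(1/r)$ and eventually becomes supersonic. This growth takes place across a layer of width at most $\theta$, and the Cauchy-Kovalevskaya theorem can cross such a layer if the data are analytic in a strip whose width does not depend on $\theta$. In the plane the term $\Phi_r/r$ is absent, and so is the logarithm.
\end{rmk}

\subsection{Proof of Theorem~\ref{thm:slender}}

Since $S'(\pm1)=0$ and $S$ is not constant, there exist $c_0>0$ and an open interval $I_0$, with closure in $(-1,1)$, where $S''\le-2c_0$. We fix $\theta$ so small that Theorem~\ref{thm:inner} applies, that the term $O(\sqrt\theta)$ in (\ref{est:u}) is at most $c_0$ in absolute value, and that $\sqrt\theta$ is small compared with $\eta$. Then we take $K_0\ge1/\ep_0(\theta)$. Let $\Phi$ and $b$ be given by Theorem~\ref{thm:ends}, and let us continue $\Phi$ by Theorem~\ref{thm:inner}.

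In the outer and inner regions we have $\psi_\omega=\omega\rho\varphi_x>0$. By (\ref{Psi}) in the former and (\ref{est:Psi}) in the latter,
$$2\psi=\omega^2(1+o(1))-\delta^2R^2\left(1+O(\sqrt\theta)\right).$$
At $t=t_*$ we have $\omega\le\delta R/2$, hence $\psi<0$. Therefore, for every $|x|\le x_1$, the function $\psi(x,\cdot)$ has exactly one zero $b(x)$. It depends smoothly on $x$, and $|b-\delta R|\le C\sqrt\theta\,\delta$. By statement~2 of Theorem~\ref{thm:ends}, it joins smoothly at $|x|=x_1$ with the function $b$ of that theorem. For $x_1\le|x|\le1$ we have $R=o(1)$, hence $|b-\delta R|\le\eta\delta$ there as well.

This defines $\B$. Near the planes $|x|=x_1$ the fluid lies in $\{t>\theta\}$, so the three potentials form a single smooth solution of (\ref{eq}), (\ref{slip}), (\ref{infty}). Its density is positive, and its supersonic region is contained in the inner region.

It remains to prove the statement about (\ref{pocket}). We set $\kappa:=c_0/3$. If $\delta_0$ is small, then $\beta^2\le\kappa\delta^2\log(1/\delta)$ is small, and in particular $(\gamma+1)M^2>1$. Since $|\nabla\varphi|^2\ge1+2\delta^2u$, by (\ref{qstar}) the flow is supersonic wherever $u\ge K$. For $K_0$ large enough we have $I_0\subset[-x_1,x_1]$, and every point of (\ref{pocket}) satisfies
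$$t\le\ell^{-6}e^{-3K/c_0}\le\theta e^{-2K/c_0}.$$
At such a point (\ref{est:u}) gives $u\ge2K-CN$, which is at least $K$ for $K_0$ large. Finally, $\beta^{-1}e^{-K/\kappa}\ge\delta/\beta>\max b$ for $\delta_0$ small, so the set (\ref{pocket}) is nonempty. \qed

\section{The subsonic problem}\label{sec:outer}

The cut-off $\chi$ varies on a very small scale, but axial symmetry compensates for this. Let $G$ be an axisymmetric vector field, possibly complex valued, with radial component $G^r$. Differentiating in the angular direction we find $|G^r|/r\le|\nabla G|$. We also have $|\chi_r|\le C/r$ and $|\chi_x|\le C/\ell$. Hence
\begin{equation}\label{cutoff}
|\dv(\chi G)|\le C|\nabla G|+C\ell^{-1}|G|\,\mathbf 1_{\{t\le\theta\}},
\end{equation}
with $C$ independent of $\theta$. The function $\ell^{-1}\mathbf 1_{\{t\le\theta\}}$ is bounded in $L^4(\R^3)$, because the cross section of $\{t\le\theta\}$ has area $\pi\theta^2\ell^{12}$.

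\subsection{Analyticity along the interface}

The next lemma is used in the proofs of both Theorem~\ref{thm:outer} and Theorem~\ref{thm:inner}. What matters is that $\sigma$ does not depend on $\theta$.

\begin{lemma}\label{lem:analytic}
There exists $\sigma\in(0,1/8]$, independent of $\theta$, such that the following holds for $\ep$ small. Let $x_0=\tanh s_0$, and let $\Phi$ be an axisymmetric solution of (\ref{mod}) in $B(x_0)$, with $|\nabla\Phi|\le2N$ and $\|D^2\Phi\|_{L^4}\le2N$ in this ball.

Then, for $0\le t\le\ell(x_0)^{-5}/8$, the functions $u(s,t)$ and $v(s,t)$ extend holomorphically in $s$ to the disc $|s-s_0|<4\sigma$. The extensions are continuous in $(s,t)$ and bounded by $CN$.
\end{lemma}

\begin{proof}
Let $\ell_0:=\ell(x_0)$. We set $(x,Y)=(x_0,0)+\ell_0Z$ and $\tilde\Phi(Z):=(\Phi(x,Y)-\Phi(x_0,0))/\ell_0$. In the ball $B:=\{|Z|<1/4\}$ we have $1/2\le\ell/\ell_0\le3/2$ and $\|\tilde\Phi\|_{W^{2,4}(B)}\le CN$, and $\tilde\Phi$ solves (\ref{mod}) with source $\ell_0f$. In these variables (\ref{cutoff}) becomes $|\dv(\chi G)|\le C(|\nabla G|+|G|)$.

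Let $\zeta(Z)$ be a smooth radial cut-off with compact support in $B$, equal to $1$ for $|Z|\le1/8$. Let $T_z$ be the map which replaces $s$ with $s+z\zeta$, and leaves $t$ and the angle unchanged. Explicitly,
$$x\mapsto x+\frac{\ell\tanh(z\zeta)}{1+x\tanh(z\zeta)},\qquad Y\mapsto\frac{Y}{(\cosh(z\zeta)+x\sinh(z\zeta))^{12}}.$$
In the variable $Z$, the map $T_z-\mathrm{id}$ is holomorphic in $z$ near $0$ and has $C^3$ norm $O(|z|)$, uniformly in $x_0$.

For small real $z$, $T_z$ is a diffeomorphism of $B$ which commutes with rotations about the axis, is the identity near $\partial B$, and preserves $\chi$. Therefore $W=\tilde\Phi\circ T_z$ solves
\begin{equation}\label{pullback}
\dv\left(A_z\nabla W+\chi F_z(Z,\nabla W)\right)=f_z\quad\text{in }B,\qquad W=\tilde\Phi\quad\text{on }\partial B,
\end{equation}
where, with $E_z:=(DT_z)^{-1}$ and $\Delta_z:=\det DT_z$,
$$A_z:=\Delta_zE_zE_z^T,\qquad F_z(Z,p):=\Delta_zE_zF(E_z^Tp),\qquad f_z:=\ell_0\Delta_z\,f\circ T_z.$$

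These coefficients are holomorphic in $z$. This is true also for $f_z$, because $T_z$ preserves the factor $f_0(t/\theta)$, while $\ell^{-12}S'$ is a polynomial divided by $\ell^3$. In the variable $Z$ the support of $f_z$ has radius at most $C\theta\ell_0^5$. Hence, for small complex $z$,
$$\|A_z-I\|_{C^1}\le C|z|,\qquad \|f_z\|_{L^4(B)}\le C\theta^{-2}\ell_0^{-2}(\theta^2\ell_0^{10})^{1/4}\le C\theta^{-3/2}.$$

Given a complex valued axisymmetric $W\in W^{2,4}(B)$, let $W'$ be the solution of
$$\Delta W'=f_z-\dv((A_z-I)\nabla W)-\dv(\chi F_z(Z,\nabla W)),\qquad W'=\tilde\Phi\ \text{ on }\partial B.$$
We recall that $W^{2,4}(B)\subset C^1(\overline B)$. By the $L^4$ estimates for the Dirichlet problem, on a ball $\|W\|_{W^{2,4}}\le C_1N$ we have
$$\|W'\|_{W^{2,4}}\le CN+C|z|C_1N+o(1),$$
and the map $W\mapsto W'$ has Lipschitz constant at most $C|z|+o(1)$. We choose $C_1$ large, then $\sigma$ small, and then $\ep$ small. For $|z|<4\sigma$ we obtain a contraction of this ball.

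The fixed point $W_z$ is holomorphic in $z$, being a uniform limit of holomorphic iterates. For real $z$ it equals $\tilde\Phi\circ T_z$, which lies in the same ball and solves (\ref{pullback}). Thus $E_z^T\nabla W_z$ is a holomorphic extension of $\nabla\Phi\circ T_z$, bounded by $CN$. We conclude by evaluating it at the points $(s_0,t)$, where $\zeta=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:outer}}

\paragraph{Existence}
For $g\in L^2\cap L^4(\R^3)$, let $\Delta^{-1}g$ be the function which vanishes at the origin and whose gradient is the convolution of $g$ with the gradient of the fundamental solution. This kernel is in $L^{4/3}$ near the origin and in $L^2$ away from it. Hence the gradient is bounded, continuous, and vanishes at infinity. Together with the Calder\'on-Zygmund inequality this gives
$$\|\Delta^{-1}g\|\le C\|g\|_{L^2\cap L^4},\qquad\text{where}\quad \|\Phi\|:=\|\nabla\Phi\|_{L^\infty}+\|D^2\Phi\|_{L^2}+\|D^2\Phi\|_{L^4}.$$

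The source $f$ is supported in $\{t\le\theta\}$ and $|f|\le C\theta^{-2}\ell^{-3}$, so $\|f\|_{L^2\cap L^4}\le C\theta^{-3/2}$. We choose $C_0$ so that $\|\Delta^{-1}f\|\le N/2$. On the set of axisymmetric functions with $\|\Phi\|\le N$, by (\ref{cutoff}), the map $\Phi\mapsto\Delta^{-1}\dv(\chi F(\nabla\Phi))$ has size $o(1)$ and Lipschitz constant $o(1)$. Therefore
$$\Phi\mapsto\Delta^{-1}\left(f-\dv(\chi F(\nabla\Phi))\right)$$
has a fixed point $\Phi^0$. Its gradient is locally H\"older continuous, so Schauder theory shows that $\Phi^0$ is smooth where $\chi$ and $f$ are smooth, namely away from the tips.

\paragraph{The dividing surface near the tips}
By (\ref{Psi}) we have $\psi^0_\omega=\omega(1+o(1))$ and
$$2\psi^0=\omega^2H-\delta^2R^2,\qquad H:=1+2\lambda^2\int_0^1(u+\chi F^x)(x,\vartheta r)\,\vartheta\,d\vartheta=1+o(1).$$
Thus there is a unique zero $b_0=\delta R(1+o(1))$. For $|x|\ge x_1$, its $t$-coordinate $t_0(s)$ is at least $4\theta$, and $r=\beta b_0\le\ell/8$.

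We claim that, at these points, the first and second derivatives of $H$ with respect to $s$ and $\log t$ are $o(1)$. Lemma~\ref{lem:analytic} and Cauchy's inequalities bound the $s$-derivatives of $u+\chi F^x$ at these points and at all smaller values of $t$. Moreover
$$tH_t=2\lambda^2J^x-2(H-1).$$
So we only need to bound $t\partial_tJ^x=r\partial_rJ^x$. The ball of radius $r/4$ around our point is contained in $\{t>\theta\}$. In this ball $\dv(\nabla\Phi^0+F(\nabla\Phi^0))=0$ and $|\nabla\Phi^0|\le N$. After scaling, interior estimates give $r|D^2\Phi^0|\le C(\theta)$, and the claim follows.

Now we differentiate twice the identity
$$2\log t_0+\log H(s,t_0)=2\log(\lambda P/\ell),$$
whose right-hand side has bounded first and second derivatives in $s$. We find that $\log(b_0/(\delta R))$ is $o(1)$ together with its first two derivatives in $s$. Since $d/ds=\ell\,d/dx$, and $\ell=o(1)$ for $|x|\ge x_1$, we conclude that
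$$\ell\,b_0'/b_0=-10x+o(1),\qquad \ell^2b_0''/b_0=80x^2+o(1).$$
This completes the proof. \qed

\section{The Cauchy problem}\label{sec:inner}

Let $I:=\{s\in\R:|\tanh s|\le x_1\}$, and let $D_k:=\{s\in\C:\dist(s,I)<k\sigma\}$. In $D_4$ the functions $x=\tanh s$ and $\ell$ are holomorphic, with $|x|\le1$ and $0<|\ell|\le2$. In $\C^2$ we use the maximum norm.

We need a version of the Cauchy-Kovalevskaya theorem in integral form. The proof is the usual one with weighted norms, in the manner of \cite{Wal}.

\begin{lemma}\label{lem:CK}
Let $0<\tau_*<\tau_0$. For $s\in D_3$, $\tau\in[\tau_*,\tau_0]$ and $|V|<3L$, let $G_0(s,\tau,V)$, $G_1(s,\tau,V)$ and $V_0(s,\tau)$ be continuous functions with values in $\C^2$, holomorphic in $(s,V)$, with $|G_i|\le L'$ and $|V_0|\le L$. Let $k(\tau,\tau')$ be a continuous matrix with norm at most one for $\tau\le\tau'$.

Then there exists $C_2$, depending only on $\sigma$, $L$, $L'$, such that for $\tau_0\le1/C_2$ the equation
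\begin{equation}\label{CK}
V(s,\tau)=V_0(s,\tau)+\int_\tau^{\tau_0}k(\tau,\tau')\Big\{\partial_s\big[G_1(s,\tau',V)\big]+G_0(s,\tau',V)\Big\}\,d\tau'
\end{equation}
has a continuous solution in $D_1\times[\tau_*,\tau_0]$, holomorphic in $s$, with $|V|\le2L$ and $|V-V_0|\le C_2\tau_0$. If the data are real for real arguments, then so is $V$.
\end{lemma}

\begin{proof}
In this proof $C$ depends on $\sigma$, $L$, $L'$. Let
$$d(s,\tau):=2\sigma-\dist(s,I)-\sigma(\tau_0-\tau)/\tau_0.$$
The set $\{d>0\}$ contains $D_1\times[\tau_*,\tau_0]$. On this set we consider continuous functions $W$, holomorphic in $s$, with norm $\|W\|:=\sup(|W|+d^{1/2}|W_s|)$.

If $H$ is holomorphic in $s$ and $|H|\le d^{-1/2}$, Cauchy's inequality on discs of radius $d/2$ gives $|H_s|\le3d^{-3/2}$. Since $d$ is increasing in $\tau$ with slope $\sigma/\tau_0$, we have
$$\int_\tau^{\tau_0}d^{-1/2}\,d\tau'\le C\tau_0,\qquad \int_\tau^{\tau_0}d^{-3/2}\,d\tau'\le C\tau_0\,d(s,\tau)^{-1/2}.$$
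Hence $\|\int_\tau^{\tau_0}kH\,d\tau'\|\le C\tau_0$.

For $\|W\|\le L$, let $H(W)$ be the expression in braces in (\ref{CK}) with $V=V_0+W$. The derivatives of $G_i$ and $V_0$ are bounded for $s\in D_2$ and $|V|\le2L$. By the chain rule,
$$|H(W)|\le Cd^{-1/2},\qquad |H(W)-H(W')|\le C\|W-W'\|\,d^{-1/2}.$$
Thus $W\mapsto\int_\tau^{\tau_0}kH(W)\,d\tau'$ is a contraction of the ball $\|W\|\le L$ for $\tau_0$ small, and its fixed point has norm at most $C\tau_0$. Starting from $W=0$, all the iterates are real for real $s$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:inner}}

\paragraph{The system in the coordinates $(s,t)$}
We have $\partial_s=\ell\partial_x-12x\,r\partial_r$ and $t\partial_t=r\partial_r$. Let us set
$$m:=\ell^{-9}rv,\qquad j:=\ell^{-10}r^2J^x,\qquad a:=u-12x\ell^8m,\qquad c:=\rho m+12xj.$$
Then the relations $\Phi_x=u$, $\Phi_r=v$ and (\ref{stream}) read
\begin{equation}\label{forms}
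\Phi_s=\ell a,\qquad t\Phi_t=\ell^9m,\qquad \Psi_s=-\ell^{10}c,\qquad t\Psi_t=\ell^{10}j.
\end{equation}
On a rectangle in $(s,t)$, functions $\Phi$ and $\Psi$ satisfying (\ref{forms}) exist if and only if
\begin{equation}\label{system}
t\,a_t=\ell^8(\partial_s-18x)m,\qquad t\,c_t=-(\partial_s-20x)j.
\end{equation}

We remove the singularity at $t=0$ by setting
$$\tau:=\sqrt t,\qquad \tau_0:=\sqrt\theta,\qquad \tau_*:=\sqrt{t_*},\qquad U:=\theta\tau u,\qquad V:=(\theta\tau a,\,c).$$
By (\ref{J}) we have $j=\tau\hat\jmath$, where
$$\hat\jmath=\frac{\tau^2}{\theta}\ell^2U+\frac{\ep\tau}{\theta^2}\ell^2U^2g_1+\frac{\delta^2}{\tau}\ell^8m^2g_2.$$
Here $\rho$, $g_1$, $g_2$ are evaluated at $z_1=\delta^2U/(\theta\tau)$ and $z_2=\delta^2\lambda^2\ell^6m^2/t^2$. In the inner region $t\ge\lambda p_0/2$, hence $\tau\ge\delta/C$ by (\ref{sizes}). It follows that, for $s\in D_4$, $\tau\in[\tau_*,\tau_0]$, and $(U,m)$ in a fixed bounded subset of $\C^2$,
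\begin{equation}\label{small}
|z_1|+|z_2|=o(1),\qquad \rho=1+o(1),\qquad \hat\jmath=\frac{\tau^2}{\theta}\ell^2U+o(1)=O(1).
\end{equation}

\paragraph{The data on the interface}
By Lemma~\ref{lem:analytic}, for $0\le t\le\theta$ the functions $u$ and $v$ extend holomorphically to $D_4$, with bound $CN$. At $t=\theta$ we therefore have
$$|U|\le C\theta^{3/2}N\le C,\qquad |j|=\theta^2|\ell^2J^x|\le C\sqrt\theta,$$
and (\ref{Psi}) gives
\begin{equation}\label{Psi0}
|\ell^{-10}(\Psi+S)|=\Big|\ell^2\int_0^\theta(u+\chi F^x)\,t\,dt\Big|\le C\sqrt\theta\qquad\text{in }D_4.
\end{equation}
Let $m_0:=\ell^{-9}S'(x)$, which is a polynomial in $x$. From (\ref{Psi0}), the third relation in (\ref{forms}), and Cauchy's inequality we deduce that
\begin{equation}\label{c0}
|c(s,\theta)-m_0|\le C\sqrt\theta\qquad\text{in }D_3.
\end{equation}
Since $\rho=1+o(1)$ and $\rho m=c-12xj$, also $m$ is bounded. Thus there exists $L$, depending only on $\gamma$ and $P$, such that $|(U,m)|\le L$ and $|V|\le L$ for $s\in D_3$ and $t=\theta$.

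\paragraph{Solution of the system}
For fixed $s$ and $\tau$ we have
$$V=\left(U-12x\ell^8\theta\tau m,\ \rho m+12x\tau\hat\jmath\right).$$
By (\ref{small}), this holomorphic function of $(U,m)$ differs from the identity by at most $C\sqrt\theta$ in the bidisc of radius $5L$. For $\theta$ small, Cauchy's inequalities and the contraction principle show that every $V$ with $|V|<3L$ has a unique preimage $(U,m)$ in the bidisc of radius $4L$. The preimage is holomorphic in $(s,V)$, smooth in $\tau$, and
\begin{equation}\label{inverse}
|(U,m)-V|\le C\sqrt\theta.
\end{equation}
We can therefore regard $m$ and $\hat\jmath$ as bounded functions of $(s,\tau,V)$. System (\ref{system}), with the given values at $t=\theta$, is equivalent to
\begin{align*}
V_1(s,\tau)&=\frac{\tau}{\tau_0}V_1(s,\tau_0)-2\theta\int_\tau^{\tau_0}\frac{\tau}{\tau'}\left(\partial_s(\ell^8m)-2x\ell^8m\right)d\tau',\\
V_2(s,\tau)&=V_2(s,\tau_0)+2\int_\tau^{\tau_0}\left(\partial_s\hat\jmath-20x\hat\jmath\right)d\tau'.
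\end{align*}
This has the form (\ref{CK}), with $\sigma$, $L$, $L'$ independent of $\theta$. For $\theta$ small, Lemma~\ref{lem:CK} provides a solution in $D_1\times[\tau_*,\tau_0]$.

The system expresses $V_\tau$ as a smooth function of $(s,\tau,V,V_s)$. Since $V$ is holomorphic in $s$, by induction it is smooth in $(s,\tau)$. The outer solution satisfies the same system near $t=\theta$ and has the same trace. Hence all derivatives of the two solutions agree on $\Sigma$. Integrating (\ref{forms}) we obtain the smooth continuation of $\Phi$ and $\Psi$.

\paragraph{Estimates}
The estimates on $\rho$ and $\varphi_x=1+z_1$ follow from (\ref{small}). The last relation in (\ref{forms}) gives
$$\Psi(s,t)=\Psi(s,\theta)-2\ell^{10}\int_\tau^{\tau_0}\hat\jmath\,d\tau'.$$
Since $\hat\jmath=O(1)$ and $\ell^{10}\le CS$, this identity and (\ref{Psi0}) imply (\ref{est:Psi}).

By Lemma~\ref{lem:CK}, (\ref{c0}) and (\ref{inverse}), we have $|m-m_0|\le C\sqrt\theta$ in $D_1$. For $s\in I$ the same bound holds for $\partial_s(m-m_0)$. Since $\ell^8(\partial_s-18x)m_0=S''(x)$, the first equation in (\ref{system}) becomes
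$$t\,a_t=S''(x)+O(\sqrt\theta).$$
We integrate it from $t$ to $\theta$. Since $a(s,\theta)=O(N)$ and $u=a+O(1)$, we obtain (\ref{est:u}). \qed

\section{Rounding the ends}\label{sec:ends}

The surface $\omega=b_0(x)$ ends with two cusps. We replace each cusp with a cone, and then we round the vertex. The gas almost stops at the vertex, so this is not a small perturbation of the velocity. We control the speed by the maximum principle instead.

In this section $\theta$, $\delta$, $M$ are fixed, constants may depend on them, and we use the original variables $X=(x,y)$. Let $\varphi^0:=x+\delta^2\Phi^0$. We have $|\nabla\varphi^0|^2\le1+C\ep N\beta^2$, with $C$ absolute. By (\ref{qstar}), for $\ep$ small we can choose $q_1$ such that
$$\sup|\nabla\varphi^0|<q_1<q_*.$$

As in \cite{Shi}, we modify the density beyond $q_1$. The function $q\mapsto q\rho(q^2)$ has positive derivative in $[0,q_1]$. We extend it to a smooth function $q\tilde\rho(q^2)$ with positive derivative, with $\tilde\rho$ constant for large $q$. Then
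$$\ba(p):=\tilde\rho(|p|^2)p$$
is smooth, and $D\ba$ is symmetric, bounded, and uniformly positive definite.

We use the following standard facts (see \cite[Chapters 4 and 10]{LU} and \cite{Lie}). Let $\A(X,p)$ be smooth, with $D_p\A$ bounded and uniformly positive definite, and with $|\A|+|D_X\A|\le C(1+|p|)$. Consider a weak solution of $\dv\A(X,\nabla\varphi)=g$, with smooth $g$ and smooth conormal data on a smooth boundary. Then $\varphi$ is smooth up to the boundary. Its derivatives on a compact set are bounded in terms of the data and of the $L^2$ norm of $\nabla\varphi$ in a neighborhood.

When $\A=\ba$ and the data vanish, the local bound for $\sup|\nabla\varphi|$ is linear in that $L^2$ norm. Indeed, it depends on $\ba$ only through the ellipticity constants, which do not change if we replace $\ba(p)$ with $\ba(kp)/k$.

\subsection{Flows near a rounded cone}

By a \emph{flow} we mean a smooth axisymmetric solution of $\dv\ba(\nabla\varphi)=0$ with $\partial\varphi/\partial n=0$ on a given wall of revolution.

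\begin{lemma}\label{lem:max}
Suppose that the speed of a flow has a local maximum at an interior point, or at a point of the wall near which the fluid is $\{\omega>b(x)\}$ with $b>0$ and $b''\ge0$. Then $\nabla\varphi$ is constant near that point.
\end{lemma}

\begin{proof}
The function $Q:=|\nabla\varphi|^2/2$ satisfies
$$\dv(D\ba(\nabla\varphi)\nabla Q)=\sum_kD\ba(\nabla\varphi)\nabla\varphi_k\cdot\nabla\varphi_k\ge0,$$
where $\varphi_k$ are the partial derivatives of $\varphi$. On the wall, with $n$ pointing into the fluid, we differentiate $\nabla\varphi\cdot n=0$ along the meridian and obtain
$$\frac{\partial Q}{\partial n}=\frac{b''}{(1+b'^2)^{3/2}}|\nabla\varphi|^2\ge0.$$
By the strong maximum principle and Hopf's lemma, $Q$ is constant near the point. The first identity then gives $D^2\varphi=0$.
\end{proof}

Let us fix a cone $\{\omega\le\alpha x\}$ with $\alpha>0$. Let $\cone$ be a smooth closed convex set of revolution, contained in the cone and equal to it outside the unit ball. We denote by $B_\Lambda$ the closed ball of radius $\Lambda$ centered at the origin.

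\begin{lemma}\label{lem:cone}
There exists $C_3$, depending only on $\cone$ and $\ba$, such that the following statements hold.
\begin{enumerate}
\item If $\Lambda\ge4$ and a flow in $B_\Lambda\setminus\cone$ has speed at most $q$ on $\partial B_\Lambda\setminus\cone$, then it has speed at most $C_3q$ in $B_1\setminus\cone$.
\item A flow in $\R^3\setminus\cone$ with bounded speed is at rest in $B_1\setminus\cone$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the meridian half-plane $(x,\omega)$. Let $\psi$ be the stream function, defined by $\ba(\nabla\varphi)=(\psi_\omega,-\psi_x)/\omega$, which vanishes on the axis and on $\partial\cone$. Integrating along the arc of $\partial B_\Lambda$ from the axis, we find $|\psi|\le Cq\omega^2$ on this arc, with $C$ depending on $\alpha$.

Since the flow is irrotational, $\psi$ solves the plane equation $\dv\ba^{-1}(\nabla\psi/\omega)=0$. So does $Cq\omega^2$. We test the difference of the two equations with $(\psi-Cq\omega^2)_+$, which vanishes on the whole boundary of the meridian section. Since $\ba^{-1}$ is strictly monotone, we obtain $\psi\le Cq\omega^2$ in the section. In the same way $\psi\ge-Cq\omega^2$.

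Let $\zeta$ be a radial cut-off supported in $B_3$ and equal to $1$ in $B_2$. Integrating by parts,
\begin{align*}
\int\zeta^2\tilde\rho|\nabla\varphi|^2\omega\,dx\,d\omega&=\int\zeta^2(\psi_\omega\varphi_x-\psi_x\varphi_\omega)\,dx\,d\omega\\
&=-2\int\zeta\psi(\zeta_\omega\varphi_x-\zeta_x\varphi_\omega)\,dx\,d\omega\le Cq\int\zeta|\nabla\varphi|\,\omega\,dx\,d\omega.
\end{align*}
Hence $\|\nabla\varphi\|_{L^2(B_2\setminus\cone)}\le Cq$, and the linear gradient bound proves statement~1.

For statement~2, let $q_\infty$ be the upper limit of the speed at infinity, attained along a sequence $X_i$. Up to subsequences and additive constants, the functions $\varphi(|X_i|X)/|X_i|$ converge, smoothly away from the origin, to a flow outside the exact cone. Its speed is at most $q_\infty$, and equals $q_\infty$ at a point of the unit sphere. By Lemma~\ref{lem:max} and connectedness, its velocity is constant. A constant axisymmetric velocity is parallel to the axis, so it is tangent to the cone only if it vanishes. Thus $q_\infty=0$, and we conclude by letting $\Lambda\to+\infty$ in statement~1.
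\end{proof}

\subsection{Proof of Theorem~\ref{thm:ends}}

In the original variables, the modified equation for $\varphi^0$ is $\dv\A(X,\nabla\varphi^0)=\lambda^2f$, where
$$\A(X,p):=\chi\,\ba(p)+(1-\chi)\left(1+\beta^2(p_1-1),p_2,p_3\right).$$
The matrix $D_p\A$ is bounded and uniformly positive definite.

\paragraph{The new ends}
We fix $\bar x<x_2<x_3<x_4<1$. Let
$$E:=\{x_2\le|x|\le1,\ \omega\le b_E(x)\},$$
where $b_E$ is smooth and $0<b_E\le b_0$ for $x_2<|x|<1$, $b_E=b_0$ for $|x|\ge x_3$, and $b_E$ vanishes at $|x|=x_2$ in such a way that $\partial E$ is smooth except at the tips. We set $b_E:=0$ for $|x|<x_2$, and $\Omega:=\R^3\setminus E$. In $\Omega\cap\{|x|\ge x_3\}$ we have $\chi=1$ and $f=0$. On $\partial E\cap\{|x|\ge x_3\}$ the flux of $\varphi^0$ vanishes, because $\psi^0=0$ there.

We describe the change at $x=-1$, the other end being treated in the same way. Given a small $d>0$, let $b_d$ coincide with $b_0$ for $x\ge-1+d$, and satisfy $b_d''=\zeta b_0''$ to the left of this point. Here $\zeta$ is a smooth function with values in $[0,1]$ which drops from $1$ to $0$ in a very short interval. Then $b_d$ is convex and increasing, $b_d\le b_0$, and $b_d$ is affine near its zero, which is larger than $-1$.

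The corresponding solid ends with a cone, with vertex $X_d$. We round this cone as in Lemma~\ref{lem:cone}, by replacing it near the vertex with $X_d+\mu\cone$, where $\mu$ is small. We call \emph{cap} the part of the new boundary within distance $\mu$ of $X_d$.

After changing both ends we obtain a smooth set $E'\subset E$, with $E\setminus E'\subset\{|x|\ge1-d\}$. Let $\Omega':=\R^3\setminus E'$. We set $\A':=\A$ in $\Omega$ and $\A':=\ba$ in $E\setminus E'$. Then $\A'$ is smooth up to $\partial\Omega'$.

\paragraph{The perturbed problem}
We look for $\varphi=\varphi^0+w$, with $w\in L^6(\Omega')$ and $\nabla w\in L^2(\Omega')$, such that
\begin{equation}\label{weak}
\int_{\Omega'}\A'(X,\nabla\varphi)\cdot\nabla\zeta=\int_\Omega\A(X,\nabla\varphi^0)\cdot\nabla\zeta\qquad\forall\zeta\in C^\infty_c(\R^3).
\end{equation}
Equivalently,
$$\int_{\Omega'}\left(\A'(X,\nabla\varphi^0+\nabla w)-\A'(X,\nabla\varphi^0)\right)\cdot\nabla\zeta=-\int_{E\setminus E'}\ba(\nabla\varphi^0)\cdot\nabla\zeta.$$
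The left-hand side defines a Lipschitz and strongly monotone operator. Hence there is a unique solution $w$, which is axisymmetric by uniqueness, and
\begin{equation}\label{energy}
\|\nabla w\|_{L^2(\Omega')}\le C|E\setminus E'|^{1/2},
\end{equation}
with $C$ independent of $d$ and $\mu$.

By (\ref{weak}), in $\{|x|<x_3\}$ the function $\varphi$ has the same source and the same flux through $\partial E$ as $\varphi^0$. In $\{|x|\ge x_3\}$ it is a flow with wall $\partial E'$. In particular $\varphi$ is smooth up to $\partial\Omega'$.

Let $\mathcal N$ be the union of the two open balls of radius $1-x_4$ centered at the tips. Outside $\mathcal N$, the local estimates for $\varphi$ are uniform in $d$ and $\mu$ for small $d$, and also uniform at infinity. By interpolation with (\ref{energy}) we have $\nabla w\to0$ at infinity, and
\begin{equation}\label{conv}
\nabla w\to0\quad\text{in }C^1(\overline{\Omega'}\setminus\mathcal N)\quad\text{as }d\to0,\text{ uniformly in }\mu.
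\end{equation}
Thus, for $d$ small, $|\nabla\varphi|\le q_1$ outside $\mathcal N$, and $\Phi:=(\varphi-x)/\delta^2$ is admissible.

\paragraph{The dividing surface}
By (\ref{weak}), the bounded axisymmetric field
$$\mathbf m:=\A'(X,\nabla\varphi)\mathbf 1_{\Omega'}-\A(X,\nabla\varphi^0)\mathbf 1_\Omega$$
is divergence free in $\R^3$. In $\overline\Omega\cap\{|x|\le x_4\}$ we set
$$\psi:=\psi^0+\int_0^\omega\mathbf m^x(x,\omega')\,\omega'\,d\omega'.$$
This is a stream function for $\varphi$ in $\{t\ge\theta\}$. It agrees with the one defined by (\ref{Psi}) for $|x|\le\bar x$, and it equals $\psi^0$ for $\omega=b_E(x)$.

Let $x_1\le|x|\le x_4$. By (\ref{conv}), for $d$ small we have $\psi_\omega\ge\omega/2$. At $\omega=b_E(x)$ we have $\psi=\psi^0\le0$, with equality where $b_E=b_0$. Hence $\psi(x,\cdot)$ has exactly one zero $b(x)\ge b_E(x)$, and $b=b_0$ for $x_3\le|x|\le x_4$.

As $d\to0$ we have $b\to b_0$ uniformly. So, for $d$ small, $b\le2\delta R$ and the zero lies in $\{t>\theta\}$. The function $b$ is smooth by the implicit function theorem, applied to a smooth extension of $\psi$ across $\partial E$.

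For $|x|\ge x_4$ we let $b$ be the profile of $E'$. This gives statements~1 and~2, together with the slip condition. We now fix $d$.

\paragraph{The speed near the caps}
It remains to show that $|\nabla\varphi|\le q_1$ also in $\mathcal N\cap\Omega'$, provided that $\mu$ is small. Once this is known, $\tilde\rho=\rho$ on the solution, and statement~3 follows.

In $\mathcal N$ the wall satisfies $b''\ge0$ away from the caps. Let $q_\mu$ be the maximum speed on the two caps. By Lemma~\ref{lem:max},
\begin{equation}\label{speed}
|\nabla\varphi|\le\max\{q_1,q_\mu\}\qquad\text{in }\mathcal N\cap\Omega'.
\end{equation}

Let us consider the functions $\varphi_\mu(X):=\varphi(X_d+\mu X)/\mu$, and the analogous ones at the other end after a reflection. They are flows in $B_{d'/\mu}\setminus\cone$, for some $d'>0$ independent of $\mu$. By (\ref{energy}) and the local estimates, the speed of $\varphi$ at distance $d'$ from $X_d$ is bounded independently of $\mu$. Statement~1 of Lemma~\ref{lem:cone} then shows that $q_\mu$ is bounded. By (\ref{speed}), the gradients of $\varphi_\mu$ are uniformly bounded.

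Along any sequence $\mu\to0$, up to subsequences and additive constants, $\varphi_\mu$ converges smoothly on compact sets, up to the wall, to a flow in $\R^3\setminus\cone$ with bounded speed. By statement~2 of Lemma~\ref{lem:cone}, this flow is at rest in $B_1\setminus\cone$. Therefore $q_\mu\to0$, and for $\mu$ small (\ref{speed}) gives $|\nabla\varphi|\le q_1$. This completes the proof of Theorem~\ref{thm:ends}, and with it the proofs of Theorems~\ref{thm:slender} and~\ref{thm:main}. \qed

\end{document}
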